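\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Sys}{\mathrm{Sys}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\vol}{\mathrm{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmNN}{Theorem}

\title{Freezing in the core of strata of translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We choose a translation surface of large genus $g$ at random, for the Masur--Veech measure, among those whose shortest saddle connection is at least $\rho$ times the largest possible. We prove that this model has a phase transition in all strata with at most $g^{1/4}$ zeroes. For $\rho$ small, the directions of the short saddle connections equidistribute. For $\rho$ close to one they concentrate around a bounded number of directions, so that the rotational symmetry of the measure is spontaneously broken.
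\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the shape of a typical translation surface of large genus that has no short saddle connection. Let $\HH=\HH(k_1,\dots,k_r)$ be a stratum of genus $g$ and let $m=2g-2+r$, so that the cone angles add up to $2\pi m$. The \emph{systole} $\Sys(S)$ is the smallest length of a saddle connection of $S$.

Boissy and Geninska \cite{BG} proposed to regard the surfaces with large systole as the core of the stratum. They proved that $\Sys(S)\le(\sqrt3\,m/2)^{-1/2}$ in area one, with equality exactly for the surfaces made of equilateral triangles (see also Judge and Parlier \cite{JP}), and they found nonglobal local maxima. Deformations toward the maxima are studied by Dey and Sanki \cite{DS}.

Random surfaces of large genus are far from this core. The Poisson limit theorems of Masur, Rafi and Randecker \cite{MRR} and their extensions \cite{Zh,FS,CM} locate the shortest saddle connections at scale $1/g$, whereas the maximum has order $1/\sqrt g$. Bowen, Rafi and Vallejos \cite{BRV} describe the local limit at scale $1/\sqrt g$. These results do not apply to the core, where a number of order $g$ of local events are forbidden simultaneously.

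For $0<\rho<1$ we put $\ell_\rho(S)=\rho\,(2\Area(S)/\sqrt3\,m)^{1/2}$, and we call $\{\Sys\ge\ell_\rho\}$ the \emph{$\rho$-core}. Let $\mathbb P_\rho$ be the Masur--Veech measure on area one surfaces, conditioned on the $\rho$-core. A \emph{bond} is an oriented saddle connection $v$ with $|v|<\frac43\ell_\rho$. Let $\beta_S$ be the probability measure on the circle that gives to the direction of each bond a mass proportional to $\frac43-|v|/\ell_\rho$. Since $\mathbb P_\rho$ is invariant under rotations, the average of $\beta_S$ is uniform. We ask whether $\beta_S$ itself is uniform.

The same question is classical for hard discs, and $\mathbb P_\rho$ is a hard disc model in which the surface is random too. In the plane, a breaking of rotational symmetry at high density has long been predicted. In the hyperbolic plane, Bowen, Michelen and Perkins \cite{BMP} recently proved that there is a phase transition. We prove that there is one in strata. In the whole paper, $g\to\infty$ along an arbitrary sequence of strata with $r\le g^{1/4}$ zeroes, for instance $\HH(2g-2)$.

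Section~2 contains the background. In Section~3 we show that the core is a crystal when $\rho$ is close to one (Theorem~\ref{th:solid}).

\begin{thmNN}
There is $\rho_1<1$ and, for every $\delta>0$, an integer $N$ with the following property. For $\rho_1<\rho<1$, with $\mathbb P_\rho$-probability tending to one, $\beta_S$ gives mass at least $1-\delta$ to a union of $N$ arcs of length $1-\rho$.
\end{thmNN}

In Section~4 we state our main result, which says that the core is a fluid for a whole interval of values of $\rho$ (Theorem~\ref{th:fluid}).

\begin{thmNN}
There is $\rho_0>0$ such that, for $0<\rho<\rho_0$, the measure $\beta_S$ converges in $\mathbb P_\rho$-probability to the uniform measure.
\end{thmNN}

For discs in a fixed space, low density is the easy regime, because one can move one disc at a time. Here, changing one edge of a triangulation forces a change along a whole cycle of the dual graph, and the graph is itself random. We instead count square-tiled surfaces with prescribed local statistics. As with the Bethe functional of a random regular graph \cite{DMSS}, the count is governed by a difference of entropies, and we must show that it has a single maximum.

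In Section~5 we cut the surfaces along horizontal slits, in the spirit of Veech's zippered rectangles, and we bound a power of the count by the partition function of a \emph{one-dimensional} gas. In Section~6 we study this gas with a transfer operator. In the last section we show that the bound is sharp.

We do not prove that there is only one critical value of $\rho$, nor that the crystal has a single orientation. Strata with many zeroes, such as the principal one, are not covered.

\section{Background}
We do not label the zeroes, and we denote their set by $\Sigma$. The stratum is locally modelled on $H^1(S,\Sigma;\C)$, which has dimension $m+1$. Let $\vol$ be the Lebesgue measure for which $H^1(S,\Sigma;\Z+i\Z)$ has covolume one. The points of this lattice are the square-tiled surfaces. For any fixed $A$, the Masur--Veech measure of a scale invariant set is proportional to the volume of its part of area at most $A$. A surface has at most $m$ translation automorphisms. Unless stated otherwise, $c$ and $C$ denote positive absolute constants whose values may change.

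A Delaunay triangulation \cite{MS} has $2m$ triangles and $3m$ edges, and contains all saddle connections shorter than $\sqrt2\,\Sys(S)$ \cite[Lemma~3.11]{ABEM}. If $e^*$ is the Voronoi edge dual to $e$, then
\begin{equation}\label{eq:area}
\Area(S)=\tfrac12\sum|e||e^*|,\qquad d\,\Area=\sum|e^*|\,d|e|.
\end{equation}

Given a triangulation by saddle connections, a class in $H^1(S,\Sigma;\mathbb R)$ is a circulation on the dual graph. Any real circulation can be rounded to an integral one by changing each value by less than one. Hence:
\begin{itemize}
\item[$(*)$] the set of classes $u$ with $|\mathrm{Re}\,u(e)|\le1$ and $|\mathrm{Im}\,u(e)|\le1$ for all edges $e$ contains a fundamental domain of the lattice.
\end{itemize}

Let $\|u\|_S=\sup_v|u(v)|/|v|$, where $v$ runs over the saddle connections. This Finsler metric is complete and $\log\Sys$ is $1$-Lipschitz for it \cite[Lemma~2.12, Corollary~2.13]{AGY}. Along a path of length $l$, the norm changes by a factor at most $e^l$ \cite[Proposition~5.5]{AG}. So for $\|u\|_S\le\zeta$ with $\zeta$ small, the surface $S+u$ is well defined. Its norm, its systole and, by \eqref{eq:area}, its area are those of $S$ up to factors $1+O(\zeta)$. We call it a \emph{$\zeta$-neighbor} of $S$.

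\begin{lemma}\label{lem:lattice}
Let $\zeta$ be small and $K\ge\zeta^{-2}$.
\begin{enumerate}
\item A measurable set $X\subset\{\Sys\ge K\}$ has at least $e^{-C\zeta m}\vol(X)$ square-tiled $\zeta$-neighbors.
\item The $\zeta$-neighbors of $N$ square-tiled surfaces with $\Sys\ge K$ fill a volume at least $e^{-C\zeta m}N/m$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the $L^1$ Delaunay triangulation of a generic $S$, each saddle connection $v$ is homotopic to an edge path of length at most $\sqrt{10}\,|v|$ \cite[Lemma~2.3]{ACM}. If $\Sys(S)\ge K/2$, this path has at most $C|v|/K$ edges. By $(*)$, the ball of radius $C\zeta^2$ for $\|\cdot\|_S$ contains a fundamental domain. So the ball of radius $\zeta$ around $S$, of volume $V(S)$, contains $e^{O(\zeta m)}V(S)$ lattice points. Replacing $S$ by a neighbor, or multiplying the radius by $1+O(\zeta)$, multiplies $V(S)$ by $e^{O(\zeta m)}$. Both statements follow by integrating $1/V(S)$, in the two possible orders, over the pairs $(S,Y)$ of neighbors with $Y$ square-tiled.
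\end{proof}

\section{Nearly maximal systole}
\begin{theorem}\label{th:solid}
There is $\rho_1<1$ and, for every $\delta>0$, an integer $N$ such that for $\rho_1<\rho<1$ and $g$ large, with $\mathbb P_\rho$-probability at least $1-e^{-m}$, the measure $\beta_S$ gives mass at least $1-\delta$ to a union of $N$ arcs of length $1-\rho$.
\end{theorem}
\begin{proof}
Let $\varepsilon=1-\rho$, and let $A=\sqrt3\,m/2\rho^2$ be the area for which $\ell_\rho=1$.

We first bound the volume of the core from below. An even permutation of $m$ letters is a product of two $m$-cycles in at least $2(m-1)!/(m+2)$ ways \cite{Za}, and at least $m!/m^r$ permutations have cycle lengths $k_i+1$. So $\HH$ contains at least $2\,m!/((m+2)m^r)$ surfaces tiled by $m$ squares. We shear each of them into equilateral triangles of side $1+\varepsilon/2$, and then move every edge by at most $c\varepsilon$. The triangulation remains Delaunay, the systole is at least $1$ and the area is at most $A$. By $(*)$, the part of the core of area at most $A$ has volume at least $(c\varepsilon^2m)^m$.

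Now let $S$ be in the core, with area in $[A,(1+\varepsilon)A]$. For a Delaunay triangle $T$, let $\sigma(T)$ be the sum of its circumradius and inradius, and let $l_T$ be its longest side. It is shown in \cite[Section~3]{BG} that $\sum|e^*|=\sum\sigma(T)$, and that $\sigma(T)\ge\sqrt3/2$ with equality only for the unit equilateral triangle. At this triangle the partial derivatives of $\sigma$ in the side lengths are positive, by symmetry and homogeneity. Also $\sigma(T)\ge l_T/2$, and $\sigma$ tends to infinity on degenerating triangles. Hence $\sigma(T)-\sqrt3/2\ge c(l_T-1)$. By \eqref{eq:area}, the integers $j_T=\lceil(l_T-1)/\varepsilon\rceil$ satisfy $\sum j_T\le Cm$.

We label each oriented edge by the point of $\varepsilon\Z^2$ nearest to its holonomy. Let $p$ be the distribution of the $6m$ labels and $H=-\sum p\log p$. The labels have bounded mean length, so for fixed $\varepsilon$ there are $e^{o(m)}$ possibilities for $p$. We count the labelled triangulations with a given $p$, with numbered triangles.

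In each triangle, let $v_1$ be a side whose label has the largest probability. The product of these $2m$ probabilities is at least $e^{-2mH}$, so these labels can be chosen in at most $e^{2mH}$ ways. The next side satisfies $|v_2-e^{2\pi i/3}v_1|\le C(l_T-1)$, so the $j_T$ and the remaining labels can be chosen in $C^m$ ways. Sides with opposite labels can be glued in at most $(6m)^{3m}e^{-3mH}$ ways. Each result accounts for a volume at most $\varepsilon^{2m+2}$, since some $m+1$ edges form a basis of $H_1(S,\Sigma;\Z)$. After dividing by the number of numberings, which is at least $(2m)!/6m$, we get a volume at most $(C\varepsilon^2m)^me^{-mH}$.

For large $m$, the part of a scale invariant set with area in $[A,(1+\varepsilon)A]$ has larger volume than its part with area at most $A$. So, with probability at least $1-e^{-m}$, some rescaling of $S$ has $H\le C_0$, an absolute constant. Then at most $e^{2C_0/\delta}$ labels account for all but $3\delta m$ oriented edges. Every bond is an edge and has weight at most $1/3$, and the total weight is at least $\sum(\frac43-|e|)\ge m$ for $\varepsilon$ small. Each label determines the direction up to $C\varepsilon$, and the theorem follows.
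\end{proof}

\section{Small systole}
\begin{theorem}\label{th:fluid}
There is $\rho_0>0$ such that for $0<\rho<\rho_0$ the following holds. With $\mathbb P_\rho$-probability tending to one, $S$ has at least $c\rho^2m$ bonds, and $\beta_S$ converges weakly, in probability, to the uniform measure.
\end{theorem}

In this section we reduce the theorem to a counting statement. From now on a square-tiled surface $Y$ may be disconnected, and $\Sigma$ is any set of vertices that contains the conical points and meets every component. We measure cone angles in units of $2\pi$, and $m$ is the total angle of $\Sigma$.

Fix an even integer $K$ and suppose that the horizontal saddle connections of $Y$ have length at least $K$. We draw all horizontal segments of length $K/2$ issued from $\Sigma$. Two consecutive ones form a segment of length $K$ bounding a half-disc. We call it a \emph{floor} if the half-disc is above it, and a \emph{ceiling} otherwise. There are $m$ of each kind. Their unit edges have \emph{positions} $1,\dots,K$ from left to right.

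These segments cut the vertical cycles of squares into \emph{cells}. A cycle that is not cut is a \emph{free column}. A cell has \emph{type} $(s,t,h)$ if it has height $h$ and goes from position $s$ of a floor to position $t$ of a ceiling. The centers of this floor and this ceiling then differ by the vector $(s-t,h)$. The cell is \emph{admissible} if this vector has length at least $K$.

\begin{lemma}\label{lem:adm}
We have $\Sys(Y)\ge K$ if and only if all cells are admissible.
\end{lemma}
\begin{proof}
Suppose $\Sys(Y)\ge K$ and take a cell with $h<K$ and centers $p,q$. Consider the planar convex hull of $p$, $q$ and the axis of the cell. Its lower half lies in the open half-disc of radius $K$ above $p$, and its upper half in the one below $q$. These contain no point of $\Sigma$, so $pq$ is a saddle connection and the cell is admissible.

Conversely, let $v=(x,h)$ be a shortest saddle connection, with $h>0$ and $|v|<K$. The disc with diameter $v$ is flat. So a column of squares whose axis passes within $1/2$ of the midpoint of $v$ joins the floor at one end of $v$ to the ceiling at the other. If this column is a cell, it is not admissible. Otherwise its lowest or its highest cell has height at most $h/2$. For this cell $|s-t|\le|x|/2+K/2$, so its vector has length at most $|v|/2+K/2<K$.
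\end{proof}

We fix $a>0$, which stands for the area per unit of angle, and we put
$$\lambda=K/a,\qquad \eta=K^2/a,\qquad y=\lambda h.$$
We give $I=\{1,\dots,K\}$ the uniform probability, and we give mass $\lambda$ to each value of $y$. Integrals over the set $\Omega$ of types $(s,t,y)$ refer to the product measure. A multiset $n=(n_\tau)_{\tau\in\Omega}$ of cells is \emph{uniform} if each position occurs $m$ times as $s$ and $m$ times as $t$, for some $m$. Then $\mu_n(\tau)=Kn_\tau/\lambda m$ is a probability density whose marginals in $s$ and in $t$ are uniform. The cells of a surface $Y$ form a uniform multiset. Its density $\mu_Y$ satisfies $\int y\mu_Y\le\Area(Y)/am$.

\begin{proposition}\label{prop:count}
If $\eta$ is smaller than an absolute constant, there are a number $J$ and a probability density $\mu_*$ on $\Omega$, with $\mu_*\ge c$ where $\eta\le y\le1$, having the following properties. Put $F(m)=(ma/e)^me^{mJ}$, and let $g\to\infty$ with $K$ and $a$ fixed. Among the square-tiled surfaces of $\HH$ with $\Sys\ge K$:
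\begin{enumerate}
\item for $0\le\xi\le1$ and $\varepsilon>0$, at most $F(m)e^{(2\xi-c\varepsilon^2)m+o(m)}$ have area at most $(1+\xi)am$ and satisfy $\int|\mu_Y-\mu_*|\ge\varepsilon$;
\item at least $F(m)e^{-o(m)}$ have area at most $am+o(m)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:fluid}]
For a Lipschitz function $\chi$ supported in $|z|\le4/3$, let $N_\chi(S)=\frac1m\sum_v\chi(v/\ell_\rho)$. There are at most $6m$ nonzero terms. A saddle connection shorter than twice the systole persists under deformation. Hence $N_\chi$ changes by $O_\chi(\zeta)$ from a surface of the core to a $\zeta$-neighbor.

Suppose first that $\chi$ is supported in $\{|\mathrm{Re}\,z|\le1/9,\ \mathrm{Im}\,z>0\}$, and let $Y$ be square-tiled with $\Sys(Y)\ge K$, where $K$ is large. Call a cell central if $h\le4K/3$ and its axis is within $K/8$ of both centers. Since $(5/8)^2+(2/3)^2<1$, the rectangle of width $K$ around such an axis is covered by the two half-discs used in Lemma~\ref{lem:adm}. So each central cell gives a saddle connection. Conversely, if $\chi(v/K)\neq0$, each column whose axis is within $K/8$ of both ends of $v$ is a central cell, and there are at least $K/10$ such columns. Therefore
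$$\frac1m\sum_v\chi(v/K)=\int\tilde\chi\,\mu_Y$$
for a function $\tilde\chi$ independent of $Y$, with $|\tilde\chi|\le10\sup|\chi|$.

Given $\varepsilon>0$, we take $\zeta$ small, $K\ge\zeta^{-2}$, $a_0=\sqrt3K^2/2\rho^2$ and $a=(1-C_1\zeta)a_0$, where $C_1$ is a large constant. Then $\rho^2\le\eta\le2\rho^2$. The $\zeta$-neighbors of the surfaces in Proposition~\ref{prop:count}(2) are in the core and have area at most $a_0m$. By Lemma~\ref{lem:lattice} they fill a volume at least $F(m)e^{-C\zeta m}$.

Now consider the surfaces of the core with $|N_\chi-\int\tilde\chi\mu_*|>\varepsilon$ and with area between $(1+C_1\zeta)a_0m$ and $(1+2C_1\zeta)a_0m$. Their square-tiled neighbors have $\Sys\ge K$, area at most $(1+C\zeta)am$ and $\int|\mu_Y-\mu_*|\ge c_\chi\varepsilon$. So these surfaces fill a volume at most $F(m)e^{(C\zeta-c_\chi\varepsilon^2)m}$. For $\zeta$ small enough we obtain
\begin{equation}\label{eq:conc}
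\mathbb P_\rho\Bigl(\Bigl|N_\chi-\int\tilde\chi\mu_*\Bigr|>\varepsilon\Bigr)\longrightarrow0 .
\end{equation}
As $\varepsilon$ is arbitrary and $N_\chi$ is bounded, $N_\chi-\mathbb E_\rho N_\chi\to0$ in probability. By rotation invariance and a partition of unity, this holds for every $\chi$.

We apply this to $\chi_j(z)=(\frac43-|z|)_+(z/|z|)^j$, modified near $0$ where there is no saddle connection. For $j\ne0$ the expectation vanishes, so $N_{\chi_j}\to0$. For $j=0$, choose $0\le\chi\le\chi_0$ supported as above, with $\chi\ge1/10$ on $[-\frac1{20},\frac1{20}]\times[1,\frac65]$. The lower bound on $\mu_*$ gives $\int\tilde\chi\mu_*\ge c\eta$. By \eqref{eq:conc}, $N_{\chi_0}\ge c\rho^2$ with probability tending to one. The Fourier coefficients $N_{\chi_j}/N_{\chi_0}$ of $\beta_S$ therefore tend to zero.
\end{proof}

\section{Walls and strips}
All cells are now admissible. An \emph{ordinary wall} is a vertical segment with a stack of cells on each side. For some $s,t<K$, the types from bottom to top are
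\begin{align*}
&(s,K,\cdot),\ (K,K,\cdot),\dots,(K,t,\cdot)&&\text{on the left,}\\
&(s+1,1,\cdot),\ (1,1,\cdot),\dots,(1,t+1,\cdot)&&\text{on the right.}
\end{align*}
A stack may also be the single cell $(s,t,\cdot)$, respectively $(s+1,t+1,\cdot)$. A \emph{circular wall} is a vertical circle with cells $(K,K,\cdot)$ on its left and cells $(1,1,\cdot)$ on its right. Two adjacent cells of a stack are separated by a \emph{tip}, where a floor and a ceiling end together.

Delete the free columns of a surface with $\Sys\ge K$ and close up the gaps. This does not change the cells. The vertical edges of the resulting \emph{reduced} surface form a collection of walls, in which each cell appears once on the left and once on the right.

Conversely, take a multiset of walls and a type preserving bijection between their left cells and their right cells. The bottoms and the tops of the cells line up into floors and ceilings. We glue each half of a floor to the half of a ceiling that has the same tip, and we let $\Sigma$ be the set of centers. All other vertices are regular, and $\Sys\ge K$ by Lemma~\ref{lem:adm}. The two constructions are inverse to each other.

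We count all objects up to isomorphism, with weight $1/|\mathrm{Aut}|$. Let $W_b(n,n')$ be the number of multisets of walls with left cells $n$ and right cells $n'$, with an extra weight $b\ge0$ for each circular wall. Put
$$n!=\prod n_\tau!,\qquad M_b(n,n')=n!\,W_b(n,n').$$
Then $M_b(n,n)$ counts the reduced surfaces with cells $n$. We now interpret the $K$-th power of the matrix $M_b$.

A \emph{configuration} is a circle $\Z/H\Z$ with a nonempty set of \emph{old} points and a nonempty set of \emph{new} points, each labelled by a position. We draw it on a cylinder of height $H$ with columns $0,\dots,K$. An old point labelled $s$ is a horizontal slit that has position $s+i$ in column $i$, for $0\le i\le K-s$. A new point labelled $t$ has position $t-K+i$ in column $i$, for $K-t<i\le K$. We require that the slits meeting any column have distinct heights and cut it into admissible cells.

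Given functions $L,R$ on $\Omega$, the \emph{weight} of a configuration is the product of $\lambda L(\tau)/K$ over the cells $\tau$ of column $0$ and of $\lambda R(\tau)/K$ over the cells of column $K$. Let $\ZZ(L,R)$ be the total weight of all configurations.

\begin{lemma}\label{lem:strip}
The product $\prod_{i=1}^KM_b(n_{i-1},n_i)$ is $n_0!$ times the number of multisets of configurations without free column whose cells in column $i$ are $n_i$, with weight $b$ for each circular wall. In particular, for $b\ge1$ and $L,R\ge0$,
$$M_b^K(n,n)\le n!\,e^{b\ZZ(L,R)}\prod_\tau\bigl(\lambda^2L(\tau)R(\tau)/K^2\bigr)^{-n_\tau}.$$
\end{lemma}
\begin{proof}
The product divided by $n_0!$ counts $K$ layers of walls in which the right cells of each layer are identified with the left cells of the next one. The two tips of a floor are $K$ layers apart. So each floor or ceiling that appears has exactly one tip in these layers. We glue each floor, along its whole length, to the ceiling that has the same tip. No conical point is created, and each component is a cylinder carrying a configuration. This is reversible.

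For the inequality, the total weight of all multisets is the exponential of the total weight of single configurations. A configuration has at most one circular wall, because all slits are renewed there.
\end{proof}

\section{A one-dimensional gas}
In this section $o(1)$ refers to $\eta\to0$, uniformly in $K$. Note that $\lambda\le\eta$. Constants that may depend on $K$ and $a$ are written $C'$. For $p=1,2,\infty$ let $\BB_p$ be the space of complex functions on $\Omega$ with the norm
$$\|L\|_{\BB_p}^2=\int\|L(\cdot,\cdot,y)\|_{L^p(I^2)}^2\,e^{2y/3}dy.$$
The dual $\BB_*$ of $\BB_1$ has the norm $\|D\|_*^2=\int\sup_{s,t}|D|^2e^{-2y/3}dy$. Let $E=e^{-y}$. For $L$ near $E$ in $\BB_2$, let $\kappa(L)$ be the unique small number for which the operator on $L^2(I)$ with kernel $\int Le^{-\kappa y}dy$ has eigenvalue $1$. It is analytic in $L$.

\begin{lemma}\label{lem:pressure}
For $\eta$ small there is an analytic function $P$ on a ball of absolute radius around $(E,E)$ in $\BB_2^2$ with the following properties, where $D=\partial P/\partial L$.
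\begin{enumerate}
\item $|P(L,R)-\kappa(L)-\kappa(R)|\le C\sqrt\eta$. On the ball of the same radius in $\BB_\infty^2$, we have $\|D-\partial\kappa/\partial L\|_*\le C\sqrt\eta$.
\item For $L,R\ge0$, the number $P$ is the abscissa of convergence of $z\mapsto\ZZ(Le^{-zy},R)$, and $\ZZ(Le^{-(P+\theta)y},R)\le C'/\theta$ for small $\theta>0$.
\item For $L,R\ge0$ in the ball of $\BB_\infty^2$, we have $D\ge0$, and $D\ge c$ where $\eta\le y\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
List the points of a configuration by height, old before new in case of a tie. The gap between two consecutive points is \emph{narrow} if it is less than $K$, and \emph{wide} otherwise. Admissibility can be checked separately on the groups of points delimited by wide gaps, and it is automatic for a group of one point. A \emph{switch} is an old point followed by a new one. Its state $(s,t,d)$ consists of the two labels and $\lambda$ times the gap. We measure states in the same way as types.

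We first ignore admissibility. Between two switches there is a run of new points and a run of old points. Summing the weights of these words gives the operator $B=AA'$, where
$$A\psi(s,t,d)=\int U_R(t,t',u)\,L(s,s',d+u+d')\,\psi(t',s',d').$$
Here the integral is over $t',s',u,d'$, the kernel $U_R=\mathrm{Id}+R+R*R+\cdots$ uses composition in the labels and convolution in the heights, and $A'$ is obtained by exchanging $L$ and $R$. We also allow $L$ to be replaced by $Le^{-zy}$ with $|z|\le1/100$.

These operators act on the functions that are $L^2$ in $d$ with values in $L^p(I^2)$, for $p=2$ or $\infty$. Bounding each factor by its $L^p(I^2)$ norm reduces their estimates to the case without labels. In that case, near $E$, we have $\int|R|e^{-y/4}\le9/10$, hence $\int U_{|R|}e^{-u/4}\le10$. The kernel $L(d+u+d')$ has Hilbert--Schmidt norm at most $Ce^{-u/4}$. The same holds with $L$ and $R$ exchanged. So $B$ is bounded and analytic. Requiring that $d$, $d'$ or some gap inside a run be narrow gains a factor $C\sqrt\eta$.

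Let $T$ be the kernel obtained by summing over the admissible words from one wide switch to the next wide switch. A word without narrow gaps contributes equally to $T$ and $B$. Each intermediate switch of a word of $T$ is narrow, so a geometric series gives $\|T-B\|\le C\sqrt\eta$. The same holds for the transposes.

At $(E,E)$ a direct computation shows that $B$ has rank one. Its kernel is $(2+o(1))e^{-d-d'}$ when $z=0$, and its eigenvalue is $(1+z)^{-2}+o(1)$. So on a ball of absolute radius, $T$ has a simple eigenvalue $\Lambda(L,R,z)$ close to $1$, and its powers on the complementary subspace are $O(2^{-k})$. We define $P$ by $\Lambda(L,R,P)=1$.

The configurations with $k\ge1$ wide switches have total weight $\mathrm{Tr}\,T^k/k$, and
\begin{equation}\label{eq:trace}
|\mathrm{Tr}\,T^k-\Lambda^k|\le C'2^{-k},
\end{equation}
because the kernels above are Hilbert--Schmidt for fixed $K$. The configurations without wide switch have total weight at most $C'$, by the same geometric series. This proves (2).

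The same construction applied to $B$ gives $\kappa(L)+\kappa(R)$. Indeed, old and new points are then independent, and for $L,R\ge0$ their total weights on a circle of height $H$ grow like $e^{\kappa(L)\lambda H}$ and $e^{\kappa(R)\lambda H}$. The identity extends by analyticity, and the first part of (1) follows.

A derivative of $B$ or $T$ in a direction $L'$ is a sum of words in which one factor is $L'$. We test it against two functions that are $L^2$ with values in $L^\infty$, using the $L^1(I^2)$ norm for this factor and the $L^\infty$ norm for the others. The estimates above give the bound $C\|L'\|_{\BB_1}$ for $B$, and $C\sqrt\eta\,\|L'\|_{\BB_1}$ for $T-B$. The left and right eigenvectors of $T$ are within $C\sqrt\eta$ of those of $B$. The formula for the derivative of a simple eigenvalue now gives the second part of (1).

For $L,R\ge0$ all terms of this formula are nonnegative. Keep only the word old, new, old, old, new, with wide gaps, differentiated at the cell between its third and fourth points. With the eigenvectors normalized close to $e^{-d}$, it contributes a quantity close to $e^{-y}/8$. This proves (3).
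\end{proof}

Write $\bar L(s,t,y)=L(K+1-s,K+1-t,y)$. By (2) and the two reflections of the cylinder, $P(L,R)=P(\bar R,\bar L)$, and $P$ is unchanged when $s$ and $t$ are exchanged in both arguments.

\begin{lemma}\label{lem:fixed}
For $\eta$ small there are $L_*\ge0$, $R_*=\bar L_*$ and $G=e^{\gamma y-w(s)-w(t)}$, with $\gamma=1+o(1)$ and $\sup|w|=o(1)$, such that at $(L_*,R_*)$
$$P=0,\qquad \partial P/\partial L=R_*G,\qquad\partial P/\partial R=L_*G,\qquad\|L_*G-1\|_*=o(1).$$
The function $\mu_*=L_*R_*G$ is a probability density with uniform marginals and $\int y\mu_*=1$, and $\mu_*\ge c$ where $\eta\le y\le1$.
\end{lemma}
\begin{proof}
Let $X$ be symmetric in $s,t$ and close to $1$ in $\BB_*$. For $(\gamma,w)$ near $(1,0)$ in $\C\times L^\infty(I)$, the function $L=X/G$ is close to $E$ in $\BB_\infty$. We impose the equations
$$P(L,\bar L)=0,\qquad\iint L\,D(L,\bar L)\,dt\,dy=1\quad\text{for all }s.$$

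Replace $P$ by $\kappa(L)+\kappa(R)$ for a moment. At $(X,\gamma,w)=(1,1,0)$, up to $o(1)$, the equations hold and their derivative is the invertible map $(\dot\gamma,\dot w)\mapsto(4\int\dot w-2\dot\gamma,\,2\dot w)$. So they have a unique nearby solution for $X$ in a ball of absolute radius. For this solution $\kappa(L)=0$ and $\partial\kappa/\partial L=\psi(s)\psi(t)$, where $\psi$ is a suitably normalized eigenfunction. The second equation reads $\psi^2=1$. Hence $\partial\kappa/\partial L=1$.

By Lemma~\ref{lem:pressure}(1) and Cauchy's estimates, the true equations also have a solution. It is analytic in $X$ and satisfies $\|D-1\|_*\le C\sqrt\eta$. So $X\mapsto\bar D$ is a contraction of a smaller ball, and it preserves nonnegative functions. Its fixed point gives $L_*=\bar D/G$ and $R_*=D/\bar G$.

The densities $L_*D=D\bar D/G$ and $D\bar D/\bar G$ both have uniform marginals. So their difference integrates to zero against $\log(\bar G/G)$, which is a function of $s$ plus a function of $t$. The integrand is nonnegative, and $D\bar D>0$ for some $y$ and all $s,t$. Hence $\bar G=G$, which gives the two derivatives. Differentiating $P(Le^{\theta y},R)=P(L,R)+\theta$ gives $\int y\mu_*=1$. The last assertion follows from Lemma~\ref{lem:pressure}(3).
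\end{proof}

We put $J=\int\mu_*\log G=1+o(1)$. The next proposition is the source of uniqueness.

\begin{proposition}\label{prop:ineq}
Let $\eta$ be small and let $\mu$ be a probability density with uniform marginals and $\bar y=\int y\mu\le2$. There are $L,R\ge0$ such that $\ZZ(Le^{-\theta y},R)\le C'\theta^{-5}$ for small $\theta>0$, and
$$\int\mu\log\frac{\mu}{LR}\le J+2(\bar y-1)_+-c\Bigl(\int|\mu-\mu_*|\Bigr)^2.$$
\end{proposition}
\begin{proof}
Here $\|\cdot\|$ is the unweighted $L^2$ norm, $\|\cdot\|_s$ is the same norm at fixed $s$, and $e_0$ is $e^{-y/2}$ normalized. The functions $f=L_*\sqrt G$ and $f'=R_*\sqrt G$ satisfy $ff'=\mu_*$. They are $o(1)$-close to $e_0$ for $\|\cdot\|_s$, uniformly in $s$, and likewise at fixed $t$.

Suppose first that $\|\sqrt\mu-\sqrt{\mu_*}\|\le c_1$, a small constant. In this case $o(1)$ means small when $\eta$ and $c_1$ are small. Define $\varphi\ge-\min(f,f')$ by $(f+\varphi)(f'+\varphi)=\mu$. Then $|\varphi|\le|\sqrt\mu-\sqrt{\mu_*}|$ and $\int|\mu-\mu_*|\le3\|\varphi\|$. The equality of the marginals gives
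\begin{equation}\label{eq:row}
\iint\varphi\,(f+f')\,dt\,dy=-\|\varphi\|_s^2\quad\text{for all }s.
\end{equation}
Let $\varphi_1(s)$, $\varphi_2(t)$ and $\varphi_0$ be the two marginals and the integral of $\varphi e_0$. We have the orthogonal decomposition
$$\varphi=\varphi_0e_0+(\varphi_1-\varphi_0)e_0+(\varphi_2-\varphi_0)e_0+\varphi_\perp,$$
and $\varphi_0=o(\|\varphi\|)$ by \eqref{eq:row}.

Let $P_1$ be the value of $P$ at $((f+\varphi)/\sqrt G,(f'+\varphi)/\sqrt G)$. We expand it at $(L_*,R_*)$, noting that $\|\varphi/\sqrt G\|_{\BB_2}\le C\|\varphi\|$. The linear term is $\int\varphi(f+f')=-\|\varphi\|^2$. By Cauchy's estimates, the rest is twice the quadratic term of $\kappa(E+\varphi e^{-y/2})$, up to $o(\|\varphi\|^2)$. Second order perturbation of a rank one operator shows that this term is $\int_I\varphi_1\varphi_2+O(|\varphi_0|\|\varphi\|)+o(\|\varphi\|^2)$. Hence
\begin{equation}\label{eq:P1}
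P_1\le-\|\varphi\|^2+\|\varphi_1\|^2+\|\varphi_2\|^2+o(\|\varphi\|^2)=-\|\varphi_\perp\|^2+o(\|\varphi\|^2).
\end{equation}

We now show that $\varphi_\perp$ controls $\varphi$. Let $q(s)=\|\varphi-\varphi_1e_0\|_s^2$. Then $q\le4$ and $q\le2\|\varphi\|^2+2\|\varphi_\perp\|_s^2$. By \eqref{eq:row} we have $2\varphi_1+\varphi_1^2+q=o(\|\varphi\|_s)$, and $\varphi_1\ge-1-o(1)$ because $\varphi\ge-f$. Therefore
$$\varphi_1(s)^2\le8q(s)^2+o(\|\varphi\|_s^2)\le C\|\varphi\|^4+C\|\varphi_\perp\|_s^2+o(\|\varphi\|_s^2).$$
Integrating this and the same inequality for $\varphi_2$ gives $\|\varphi\|\le C\|\varphi_\perp\|$. So $P_1\le-c\|\varphi\|^2$ by \eqref{eq:P1}.

We take $L=e^{-P_1y}(f+\varphi)/\sqrt G$ and $R=(f'+\varphi)/\sqrt G$. Lemma~\ref{lem:pressure}(2) bounds $\ZZ$, and
$$\int\mu\log\frac\mu{LR}=J+\gamma(\bar y-1)+P_1\bar y.$$
As $\mu$ is close to $E$ we have $\bar y\ge1/2$, and this case is proved.

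Suppose now that $\|\sqrt\mu-\sqrt{\mu_*}\|>c_1$. Let $\alpha$ be the norm of the operator on $L^2(I)$ with kernel $\int\sqrt\mu\,e^{-y/2}dy$, and take $L=R=\sqrt\mu\,e^{-y/2}/\alpha$. The powers of the operator $\int L\,dy$ have trace at most $K$, so the sets of old points on $\Z/H\Z$ have total weight at most $KH^2$. The same holds for new points, and this bounds $\ZZ$. The integral equals $\bar y+2\log\alpha$.

There are nonnegative unit vectors $\psi,\psi'$ with $\|\sqrt\mu-\psi(s)\psi'(t)e_0\|^2\le2-2\alpha$. Since the marginals are uniform, $\|\psi-1\|^2$ and $\|\psi'-1\|^2$ are also at most $2-2\alpha$. So $\|\sqrt\mu-e_0\|^2\le18(1-\alpha)$, and $\alpha\le1-c$. As $J=1+o(1)$, the result follows.
\end{proof}

\section{Number of square-tiled surfaces}
We now prove Proposition~\ref{prop:count}. Here $K$ and $a$ are fixed, and the implied constants may depend on them. Let $|n|=\sum h\,|n_{(s,t,h)}|$. A multiset with $|n|=O(m)$ involves $O(\sqrt m)$ types, and there are $e^{O(\sqrt m)}$ such multisets.

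\subsection{Upper bound}
Let $n$ be uniform with $Km$ cells and $\bar y=\int y\mu_n\le2$. We apply Lemma~\ref{lem:strip} to $(Le^{-\theta y},R)$, where $L,R$ come from Proposition~\ref{prop:ineq}, $\theta=m^{-1/7}$ and $b=(1-e^{-\theta})^{-1}$. Since $n_\tau=\lambda m\mu_n(\tau)/K$, Stirling's formula gives
\begin{equation}\label{eq:upper}
\frac1K\log M_b^K(n,n)\le\log F(m)+2m(\bar y-1)_+-cm\Bigl(\int|\mu_n-\mu_*|\Bigr)^2+O(m^{6/7}).
\end{equation}
A surface is recovered from its reduction by inserting free columns along the circular walls. If there are $j$ such walls, at most $e^{\theta A}b^j$ of the resulting surfaces have area at most $A$. Moreover $M_b(n,n)^K\le M_b^K(n,n)$. Summing over $n$ proves Proposition~\ref{prop:count}(1).

\subsection{Lower bound without prescribed zeroes}
A multiset is \emph{balanced} if each position occurs as often as $s$ and as $t$. The columns of a configuration are balanced.

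\begin{lemma}\label{lem:pad}
Let $n,n'$ be balanced with $|n|=|n'|$. There is a configuration of height $O(1+|n-n'|)$, without circular wall or free column, whose columns $p_0,\dots,p_K$ satisfy $n+p_0=n'+p_K$. If the numbers of occurrences of the positions in $n$ differ by at most $j$, then with an additional height $O(j)$ we can make $n+p_0$ uniform.
\end{lemma}
\begin{proof}
The multisets $(n'-n)_+$ and $(n-n')_+$ have the same height and the same defect of balance. We add to both the same collection of cells $(s,t,K)$, with many of each type, so that they become balanced. Further cells $(s,s,K)$ give uniformity if it is required.

Place each original cell $(s,t,h)$ between cells $(1,s,K)$ and $(t,1,K)$, and order the remaining ones along an Euler circuit. This gives two cyclic stacks of the same height $H$. We insert a cell $(1,1,H+2K)$ in each, taking it into account for uniformity. We use the two stacks as old and new points, each facing the tall cell of the other. Two slits at vertical distance less than $K$ then bound an original cell, so the configuration is admissible. Every position occurs in every column, so there is no circular wall or free column.
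\end{proof}

Adding $j$ fixed ordinary walls to multisets of $O(m)$ walls divides $M_0$ by at most $e^{O(j\log m)}$. We use this each time we apply the lemma.

\begin{lemma}\label{lem:lower}
For each large $m_0$, put $n_*=\lambda m_0\mu_*/K$. There is $n$ with $|n-n_*|=O(m_0^{0.93})$ and $M_0(n,n)\ge F(m_0)e^{-O(m_0^{0.94})}$.
\end{lemma}
\begin{proof}
We use the operator $T$ at $(L_*,R_*)$, where $\Lambda=1$. Choose $k$ with $k|\partial_z\Lambda|=Km_0+O(1)$. By \eqref{eq:trace}, the configurations with $k$ wide switches, one of them marked, have total weight close to $1$. We choose one at random according to its weight, and we call its columns $n_0,\dots,n_K$.

The generating function of $n_{0,\tau}$ is obtained by replacing $L_*$ by $L_*+\theta L_*1_\tau$ in $\mathrm{Tr}\,T^k$. Its logarithm is $k\log\Lambda+O(1)$ for $|\theta|\le c/\|L_*1_\tau\|_{\BB_2}$. By Lemma~\ref{lem:fixed} and Cauchy's estimates,
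$$\mathbb E(n_{0,\tau}-n_{*,\tau})^2=O\bigl(k\,L_*(\tau)e^{y/3}\bigr).$$
The same holds for $n_K$ and $R_*$. Since $L_*G\in\BB_*$, we have $L_*=O(e^{-0.6y})$. So the square roots of these bounds are summable over $\tau$, even after multiplication by $h+|\log L_*(\tau)|$. Thus, with probability at least $1/2$, both $|n_0-n_*|$ and $|n_K-n_*|$ are $O(\sqrt{m_0})$, and the logarithm of the weight is
$$\sum_\tau n_{*,\tau}\log\bigl(\lambda^2L_*(\tau)R_*(\tau)/K^2\bigr)+O(\sqrt{m_0}).$$
This bounds the number of such configurations from below. In each of them every position occurs in every column, so all walls are ordinary.

We fix the most frequent sequence $(n_i)$ and apply Lemma~\ref{lem:strip}. We then add the configuration of Lemma~\ref{lem:pad}, keeping the notation $n_i$. Now $n_0=n_K$ is uniform, hence so are all the $n_i$, and
\begin{equation}\label{eq:cycle}
\prod_{i=1}^KM_0(n_{i-1},n_i)\ge F(m_0)^Ke^{-O(m_0^{2/3})}.
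\end{equation}

The cycle can be started anywhere, so the left side is at most $M_b^K(n_i,n_i)$ for each $i$. All the $n_i$ have the same height, so $\bar y=1+O(m_0^{-1/2})$ for each of them. Comparing with \eqref{eq:upper} gives $\int|\mu_{n_i}-\mu_*|=O(m_0^{-1/14})$. Since $\mu_*$ decays exponentially and $|n_i|=|n_*|+O(\sqrt{m_0})$, we get $|n_i-n_*|=O(m_0^{0.93})$ for all $i$.

Take the largest factor $M_0(n_{i-1},n_i)$ in \eqref{eq:cycle} and apply Lemma~\ref{lem:pad} to $n_{i-1},n_i$. After adding the walls of all $K$ layers of that configuration, the left cells and the right cells both equal $n=n_{i-1}+p_0+\dots+p_{K-1}$. This $n$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:vertices}
If $|n|=O(m)$, then at least half of $M_0(n,n)$ comes from surfaces for which $\Sigma$ has $O(\sqrt m\log m)$ points.
\end{lemma}
\begin{proof}
Fix the walls and choose the bijection at random, one pair at a time. The points of $\Sigma$ correspond to the closed curves formed by floors and ceilings joined at their tips. At each stage, two arcs of these curves start from each unmatched cell, and they end at unmatched cells. Let $Q$ be the number of closed curves plus the number of arcs with both ends at the same cell. Initially $Q=0$, since the walls are ordinary.

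When a given cell is matched, $Q$ increases by at most $2$. It can increase only if the partner is joined to this cell by one arc or by two consecutive arcs, and there are at most four such partners. So the expected final value of $Q$ is at most $\sum_\tau\sum_{j\le n_\tau}8/j=O(\sqrt m\log m)$. Markov's inequality concludes.
\end{proof}

\subsection{Prescribing the zeroes}
We use three classical surgeries (see \cite{KZ,BG}). They preserve square-tiled surfaces and the condition $\Sys\ge K$, because a saddle connection that enters the added piece travels at least $K$ in it.

\emph{Cylinder.} Cut along a saddle connection $v$ and insert a parallelogram with sides $v$ and $w$, whose two sides $w$ are glued together. Here $w$ is horizontal or vertical, has length $2K$, and makes an angle at least $\pi/4$ with $v$. The total angle increases by $1$. If the ends of $v$ are distinct, they merge. If they coincide, this point splits into two points joined by $w$. In the same way, we can cut along $j$ horizontal saddle connections of length $2K$ and insert a single cylinder made of $j$ squares.

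\emph{Handle.} Insert a cylinder along a loop $v$, and then another one along $w$. The number of points is unchanged and the angle increases by $2$. The cyclic order of the old directions is kept. At the place of each end of $v$ there is now a copy of $w$, which is a loop bounding a sector of a half turn. Call such a loop \emph{good} if it is horizontal and this sector lies above it. At most two further handles create a good loop at either place.

\emph{Slit.} Let $v$ join two distinct points. Cut along $v$ and along a copy of $v$ in a square torus of side $4\lceil|v|\rceil$, and glue crosswise. The angle of each end increases by $1$. We may also mark a vertex of the torus at distance at least $K$ from the slit. It is joined to both ends by saddle connections of length $O(|v|)$.

\begin{proof}[Proof of Proposition~\ref{prop:count}(2)]
We take $m_0=m-m^{0.95}$. Lemmas~\ref{lem:lower} and~\ref{lem:vertices} give $F(m)e^{-o(m)}$ surfaces with $\Sys\ge K$, total angle $m_0+O(m^{0.93})$, area $am+o(m)$, and at most $m^{2/3}$ points in $\Sigma$. We transform each of them into a surface of $\HH$.

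We first reduce $\Sigma$ to one point. In each component, take a shortest spanning tree of $\Sigma$, or a shortest saddle connection if there is only one point. These are disjoint Delaunay edges. Each cell joins its two centers by a path of length at most $h+K$, and these paths connect $\Sigma$ in each component. Any $m^{2/3}$ cells have total height $O(m^{0.93})$, so this also bounds the total length of the chosen edges.

In each component, one or two cylinders, starting from a chosen edge, create a horizontal saddle connection of length $2K$. We insert a single cylinder along all of these. The surface is now connected, and the chosen edges together with the new sides form a connected graph containing $\Sigma$. We insert cylinders along its edges until one point remains. We then add handles on loops of length $2K$ until the angle is $m-m^{0.7}+O(1)$.

Next we divide the cone into sectors of angle between $m^{1/3}$ and $2m^{1/3}$. In a sector, let $l$ be the distance from the vertex to the Voronoi graph. The Voronoi cell has area at least $\pi m^{1/3}l^2$ in this sector, so the sum of the numbers $l$ is $O(m^{2/3})$. There is a Delaunay edge of length at most $2l$ that starts within a quarter turn of the sector. We create good loops at both ends of each of these edges. This adds $O(m^{2/3})$ to the angle and to the area. Consecutive good loops are now at most $5m^{1/3}$ apart in angle.

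Let $k_r$ be the largest order, so that $k_r+1\ge m^{3/4}$. We select good loops that divide the cone into one arc of angle between $k_i+1-10m^{1/3}$ and $k_i+1$ for each $i<r$ with $k_i>10m^{1/3}$, and one last arc. We insert a single cylinder along these loops, in their cyclic order. Each arc closes up into a point $x_i$ on the bottom of the cylinder, and the last one gives $x_r$. The sectors above the loops form a single point $x$ on the top, joined to each $x_i$ by a vertical side.

For each remaining index $i$ we create a marked point $x_i$, by a slit along the side joining $x_r$ to $x$. For every $i<r$ we then raise the angle of $x_i$ to $k_i+1$, by slits along a saddle connection of bounded length from $x_i$ to $x$. This takes $O(rm^{1/3})$ operations, so the total angle is still less than $m$. Finally we merge $x$ with $x_r$ by a cylinder, and we add handles at this point until the total angle is $m$. There is no parity obstruction, since the total angle of a connected surface has the parity of its number of points.

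The resulting surface lies in $\HH$, and it has $\Sys\ge K$ and area $am+o(m)$. We have added $O(m^{0.95})$ parallelograms and tori, each of which can be located in $m^{O(1)}$ ways. So each final surface comes from at most $e^{o(m)}$ initial ones. This proves the proposition and completes the proof of Theorem~\ref{th:fluid}.
\end{proof}

\end{document}
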